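\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\vg}{\check{g}_2}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Quantum invariants and the minimal genus]{Quantum invariants determine the minimal genus of virtual links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define a family of virtual link invariants by stacking parallels of a link in a thickened surface and taking the Kauffman bracket of each layer. These stacked brackets can be computed from any diagram, and each has a genus which bounds the virtual genus from below. We prove that for every virtual link some stacked bracket attains the virtual genus. The proof constructs a destabilizing annulus from the vanishing of coefficients in a $U_q(\mathfrak{sl}_2)$ state sum. As a first application, we show that Kauffman's finite type invariants determine the virtual genus, decide whether a virtual link is classical, and detect the unknot among virtual knots. As a second application, we recover from the stacked brackets all the cabled Dye--Kauffman surface brackets of the minimal representative. In contrast, there are links of every virtual genus $g\ge2$ for which the $U_q(\mathfrak{gl}(m|n))$ polynomials of Chrisman, Davis, and Poudel have symplectic rank zero for all $m,n$ and all parallels.
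\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A virtual link \cite{kauffman} is a link in a thickened closed oriented surface $\Sigma\times[0,1]$, taken up to isotopy, orientation preserving homeomorphisms of $\Sigma$, and stabilization. Kuperberg \cite{kuperberg} proved that exactly one representative admits no destabilization. The total genus of its surface is the \emph{virtual $2$-genus} $\vg(L)$. It vanishes exactly when $L$ is classical.

Virtual links can be recognized by normal surface theory \cite{manturov_long}, but in practice $\vg(L)$ is estimated with polynomial invariants. These include the surface bracket \cite{dye_kauffman_surf}, the arrow polynomial \cite{dye_kauffman_arrow,miyazawa}, and the Carter--Silver--Williams polynomial \cite{CSW}. Chrisman, Davis, and Poudel \cite{CDP} extended the last of these to the quantum supergroups $U_q(\mathfrak{gl}(m|n))$, with the aim of improving the estimate by varying $(m,n)$. They point out that each of the earlier computable bounds fails on some example.

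This raises the question of whether quantum invariants can determine the virtual $2$-genus of every link. We show here that they can. The group $U_q(\mathfrak{sl}_2)$ is enough, provided that all colors are used and that homology classes are replaced by curves.

\subsection{Main idea}
There are two difficulties. The first is that the surface bracket is an invariant of links in a fixed thickened surface. Its states are simple multicurves, and these are all trivial as virtual links. Two simple curves at different heights, however, can form a virtual link of any genus. We therefore stack several parallels of $L$ above one another and smooth only the crossings within each layer. The result is a linear combination of layered virtual links which is unchanged by stabilization. Stacks of virtual links were studied by Winter \cite{winter,winter_kishino}. Stable classes of curves appear as coefficients of a bracket in work of Manturov \cite{manturov_surf}.

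The second difficulty is cancellation. We must show that if the brackets of all parallels of $L$ avoid a curve on $\Sigma$, then $L$ can be destabilized. Nothing of this kind holds for a single bracket: Ren \cite{ren} found a knot in the solid torus whose bracket has degree less than its wrapping number. We treat all colors at once, as one $q$-hypergeometric sum. Such a sum satisfies recursions, and its support can end only where their leading coefficients vanish. We show that these zeros come from solutions of a piecewise linear system. For the $R$-matrix state sum, the solutions are embedded surfaces, and the position of a zero bounds the Euler characteristic from below.

The estimate for the zeros is modeled on Kashiwara's proof that Bernstein--Sato polynomials have negative roots \cite{kashiwara}. For the $q$-difference setting see Sabbah \cite{sabbah}, and for recursions of state sums see \cite{WZ,garoufalidis_le,garoufalidis}. The five factorials of the $R$-matrix are known to correspond to five ideal tetrahedra, following Kashaev, D.~Thurston, and Yokota; see \cite{cho_murakami,mcphail}. Euler characteristics of normal surfaces occur as exponents in state sums in \cite{FKB}.

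\subsection{Main result}
A \emph{color} of a virtual link $L$ assigns a number of parallel copies to each component. For a sequence $\bn=(n^1,\ldots,n^k)$ of colors, the \emph{stacked bracket} $B_{\bn}(L)$ is a $\Z[A^{\pm1}]$-linear combination of virtual links, each consisting of $k$ layers of simple closed curves. Let $g(B_{\bn}(L))$ be the largest virtual $2$-genus of a term with nonzero coefficient. The genus of a term is found by repeatedly removing bigons and destabilizing the diagram, so $g(B_{\bn}(L))$ is a combinatorial quantity.

\begin{theorem*}
Each $B_{\bn}$ is an invariant of virtual links. For every virtual link $L$,
\[
\vg(L)=\max_{\bn}\, g\big(B_{\bn}(L)\big).
\]
\end{theorem*}

This is Proposition \ref{prop_invariance} together with Theorem \ref{thm_main}. The proof gives no bound on the size of the colors required.

\subsection{Application: finite type invariants}
After the substitution $A=e^{\hbar}$, the coefficients of the stacked brackets are finite type invariants in the sense of Kauffman \cite{kauffman}. Hence two virtual links with the same finite type invariants have the same virtual $2$-genus. In particular, a non-classical virtual link never has the finite type invariants of a classical link.

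We also show that these invariants detect the unknot among virtual knots (Theorem \ref{thm_finite_type}). This includes the case of classical knots. For that case we use an observation recorded in \cite{ren}: if colored brackets detect wrapping number zero, then the colored Jones polynomials detect the unknot. The premise is the case $p=0$ of Theorem \ref{thm_disc}.

\subsection{Application: the Dye--Kauffman surface bracket}
By Kuperberg's theorem, the surface brackets of the parallels of the minimal representative are virtual link invariants, up to a homeomorphism of the surface. To compute them from their definition one must first find that representative. Theorem \ref{thm_surface} shows that the stacked brackets of an arbitrary diagram carry exactly the same information.

\subsection{Organization}
Section \ref{sec_stacked} defines the stacked bracket. Section \ref{sec_support} proves the algebraic result on supports of $q$-hypergeometric sums, and Section \ref{sec_discs} applies it to links in a solid torus. The main theorem is proved in Section \ref{sec_sharp}. Section \ref{sec_applications} contains the applications and two examples, one of which compares our bound with the $U_q(\mathfrak{gl}(m|n))$ polynomials.

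\section{The stacked bracket}\label{sec_stacked}

Section \ref{sec_review} fixes notation. The invariant is defined in Section \ref{sec_defn}, and its terms of top genus are described in Section \ref{sec_filling}.

\subsection{Review: virtual links and the surface bracket}\label{sec_review}
Surfaces carrying virtual links are closed and oriented, but may be disconnected. Links have ordered components. A \emph{destabilization} cuts $\Sigma\times[0,1]$ along an annulus which misses the link and is isotopic to $\gamma\times[0,1]$, caps the result, and discards any empty components. It is required that the annulus does not cut off a ball disjoint from the link. A representative is \emph{irreducible} if it has no destabilization. Every virtual link has a unique irreducible representative up to homeomorphism, and this remains true when the components carry labels \cite{kuperberg}.

Put $d=-A^2-A^{-2}$. A \emph{multicurve} is an isotopy class of finite unions of disjoint essential simple closed curves, possibly empty. The Kauffman bracket relations expand a diagram $D$ on $\Sigma$ uniquely as a linear combination $\langle D\rangle_\Sigma$ of multicurves. This is the \emph{surface bracket}. It is an invariant of framed links in $\Sigma\times[0,1]$.

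A \emph{color} is a tuple $n=(n_i)$ of nonnegative integers indexed by the components. The diagram $D^n$ has $n_i$ blackboard parallel copies of the $i$-th component.

\subsection{The definition}\label{sec_defn}
Consider unoriented virtual links whose components are labeled by elements of $\{1,\ldots,k\}$. By Kuperberg's theorem, each is uniquely a split union of some number $j$ of unknots with a link $C'$ that has no split unknotted component. Let $\mathcal V_k$ be the free $\Z[A^{\pm1}]$-module on the types of such links $C'$, including the empty link. The \emph{class} of the split union is $d^jC'\in\mathcal V_k$.

A tuple $C=(C_1,\ldots,C_k)$ of multicurves on $\Sigma$ determines a \emph{layered link}, in which $C_i$ lies at height $i/(k+1)$ and has label $i$. Write $[C]\in\mathcal V_k$ for its class.

\begin{definition}[Stacked bracket]
Let $D$ be a diagram of $L$ on $\Sigma$ in which every component has self-writhe zero. Write $\langle D^n\rangle_\Sigma=\sum_C c_n(C)\,C$. For $\bn=(n^1,\ldots,n^k)$, set
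\[
B_{\bn}(L)=\sum_{C_1,\ldots,C_k}c_{n^1}(C_1)\cdots c_{n^k}(C_k)\,[C_1,\ldots,C_k]\in\mathcal V_k.
\]
The \emph{genus} $g(B_{\bn}(L))$ is the largest virtual $2$-genus of a basis element with nonzero coefficient, and is $0$ if there is none.
\end{definition}

\begin{proposition}\label{prop_invariance}
$B_{\bn}(L)$ is an invariant of the virtual link $L$, and $g(B_{\bn}(L))\le\vg(L)$.
\end{proposition}

\begin{proof}
On a fixed surface, invariance follows from that of the surface bracket, because the self-writhes determine the framing. Homeomorphisms preserve every class $[C]$.

A contractible circle in a layer is a split unknot. Thus $B_{\bn}(L)$ is also the sum, over all $k$-tuples of Kauffman states of $D^{n^1},\ldots,D^{n^k}$, of a power of $A$ times the class of the layered link formed by the states. These links lie over a neighborhood of $D$. A stabilization away from $D$ therefore changes no term of this sum. The inequality follows by computing on a surface of minimal genus.
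\end{proof}

\subsection{Filling tuples}\label{sec_filling}
A family of multicurves \emph{fills} $\Sigma$ if every essential simple closed curve has positive geometric intersection number with one of them. Let $\kappa(\Sigma)$ be the sum of the squares of the genera of the components of $\Sigma$. Destabilization never increases $\kappa$, and it decreases $\kappa$ when the curve $\gamma$ is essential.

\begin{lemma}\label{lemma_filling}
Let $\Sigma$ and $\Sigma'$ have no sphere components, and let $C$ be a tuple which fills $\Sigma$. Then the layered link $C$ is irreducible, and $[C]$ is a basis element of genus $g(\Sigma)$. If $C'$ is a tuple on $\Sigma'$ and $[C']$ is a multiple of $[C]$, then $\kappa(\Sigma')\ge\kappa(\Sigma)$. If moreover $\kappa(\Sigma')=\kappa(\Sigma)$, then $C'=\phi(C)$ for an orientation preserving homeomorphism $\phi:\Sigma\to\Sigma'$.
\end{lemma}

\begin{proof}
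If a vertical annulus over $\gamma$ misses the link, then every curve of $C$ can be homotoped off $\gamma$. So $\gamma$ is inessential. The ball cut off by the annulus contains no component of the link, since all components are essential. This proves the first claim.

By uniqueness, $C'$ destabilizes to $C$ together with some unknots on spheres. This gives the inequality. In the case of equality $C'$ fills $\Sigma'$, for otherwise we could begin by destabilizing along an essential curve. So $C'$ is irreducible, and uniqueness provides a homeomorphism of thickened surfaces carrying $C$ to $C'$. It is isotopic to $\phi\times\mathrm{id}$ for some $\phi$, and homotopic multicurves are isotopic.
\end{proof}

\section{Supports of $q$-hypergeometric sums}\label{sec_support}

This section is purely algebraic. Its result is stated in Section \ref{sec_critical} and proved in Sections \ref{sec_torus}--\ref{sec_support_proof}.

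\subsection{Critical points}\label{sec_critical}
Let $\mathbb K=\bigcup_k\Q(v^{1/k})$. Put $\{t\}=v^t-v^{-t}$ and $\{t\}!=\{1\}\cdots\{t\}$. Fix direct summands $\LL_0\subset\LL\subset\Z^N$ and signs $\epsilon_1,\ldots,\epsilon_N$. Let $\LL^+$ be the set of $t\in\LL$ with all coordinates $t_j\ge0$. We assume:
\begin{enumerate}
\item[(H1)] Every coset of $\LL_0$ meets $\LL^+$ in a finite set.
\item[(H2)] There are positive integers $m_j$ such that $\sum_{j:\,t_j<0}\epsilon_jm_j<0$ for all $t\in\LL\smallsetminus\LL^+$.
\end{enumerate}
Fix also a rational quadratic form $Q$ on $\LL$, a rational linear form $\lambda$ on $\LL$, and a homomorphism $\varsigma:\LL\to\{\pm1\}$. Let $\Gamma(t)=\prod_j(\{t_j\}!)^{\epsilon_j}$ on $\LL^+$, and let $\Gamma=0$ on the rest of $\LL$. The sum to be studied is
\[
F(\bar t)=\sum_{t\in\bar t}\varsigma(t)\,v^{Q(t)+\lambda(t)}\,\Gamma(t),\qquad \bar t\in\LL/\LL_0 .
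\]
Write $dQ_\eta(t)=Q(t+\eta)-Q(t)-Q(\eta)$.

\begin{definition}[Critical point]
Let $\eta\in\LL_0\otimes\Q$ and $\mu\in\Q_{\ge0}^N$ satisfy $\mu_j\eta_j=0$ for all $j$. Put $\xi_j=\epsilon_j(\mu_j-|\eta_j|)$. The pair $\omega=(\eta,\mu)$ is a \emph{critical point} if the linear form
\[
\ell_\omega=\sum_j\xi_jt_j-dQ_\eta
\]
on $\LL$ vanishes on $\LL_0$. Its \emph{exponent} is
\[
e(\omega)=\lambda(\eta)-\tfrac12\sum_j(\xi_j+\mu_j).
\]
We write $\omega'\preceq\omega$ if, for each $j$, the pair $(\eta_j',\mu_j')$ is a nonnegative multiple of $(\eta_j,\mu_j)$.
\end{definition}

\begin{theorem}\label{thm_support}
Let $\ell\ne0$ be a rational linear form on $\LL/\LL_0$ such that $F$ vanishes wherever $\ell>0$. Let $\tau\in\LL/\LL_0$ satisfy $\ell(\tau)=0$ and $F(m\tau)\ne0$ for all $m\ge0$. Then there is a critical point $\omega$ such that:
\begin{enumerate}
\item $\ell_\omega=r\ell$ for some $r>0$;
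\item $e(\omega)\ge0$;
\item every critical point $\omega'\preceq\omega$ has $\ell_{\omega'}(\tau)=0$;
\item the only critical point $\omega'\preceq\omega$ with $\ell_{\omega'}=0$ is $\omega'=0$.
\end{enumerate}
\end{theorem}

\begin{example}
The sum $\sum_k(-1)^kv^{kn-k}\{n\}!/(\{k\}!\{n-k\}!)$ is $1$ for $n=0$ and vanishes for $n>0$. Here $\ell=n$ and $\tau=0$. The required critical point has $\mu=0$, and $\eta$ is the vector with $k=-1$, $n=0$. It has $\ell_\omega=2n$ and $e(\omega)=0$.
\end{example}

\subsection{The quantum torus}\label{sec_torus}
For $\omega=(\xi,\eta)\in\Z^N\oplus\Z^N$, define an operator on functions on $\Z^N$ by
\[
(X^\omega f)(t)=v^{\xi\cdot t+\xi\cdot\eta/2}f(t+\eta).
\]
These \emph{monomials} form a basis of a $\mathbb K$-algebra $\cT$. With $\langle\omega,\omega'\rangle=\xi\cdot\eta'-\xi'\cdot\eta$, we have
\begin{equation}\label{eqn_conj}
X^{\omega'}X^\omega X^{-\omega'}=v^{\langle\omega,\omega'\rangle}X^\omega .
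\end{equation}
We call $\langle\omega,\omega'\rangle$ the \emph{$\omega$-weight} of $X^{\omega'}$. Let $Z_j$ be multiplication by $v^{t_j}$, and let $S_j$ be the unit shift in $t_j$. Let $I$ be the left ideal generated by the $N$ trinomials
\begin{equation}\label{eqn_trinomial}
S_j-vZ_j+v^{-1}Z_j^{-1}\quad(\epsilon_j=1),\qquad\quad S_j^{-1}-Z_j+Z_j^{-1}\quad(\epsilon_j=-1).
\end{equation}
Denote by $\one$ the class of $1$ in $\cT/I$.

\begin{lemma}\label{lemma_annihilate}
If every monomial of $P\in I$ has $\eta\in\LL$, then $P\Gamma=0$ as a function on $\LL$.
\end{lemma}

\begin{proof}
Let $\cT$ act on functions $\Z^N\to\mathbb K((\varepsilon))$, with $S_j$ as before and with $Z_j$ acting as $\exp(\varepsilon^{m_j})v^{t_j}$. For this action, the trinomials have a unique common solution $\Gamma_\varepsilon$ with $\Gamma_\varepsilon(0)=1$. It is a product of functions of one variable. The $j$-th factor has constant term $(\{t_j\}!)^{\epsilon_j}$ and no pole if $t_j\ge0$. It has order $-\epsilon_jm_j$ in $\varepsilon$ if $t_j<0$. By (H2), the restriction of $\Gamma_\varepsilon$ to $\LL$ has no poles, and its constant term is $\Gamma$. Now restrict $P\Gamma_\varepsilon=0$ to $\LL$ and set $\varepsilon=0$.
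\end{proof}

For any rational $\omega=(\xi,\eta)$ with $\eta\in\LL\otimes\Q$, let $\ell_\omega$ be the linear form $\xi\cdot t-dQ_\eta(t)$ on $\LL$. For two such vectors,
\begin{equation}\label{eqn_pairing}
\langle\omega,\omega'\rangle=\ell_\omega(\eta')-\ell_{\omega'}(\eta).
\end{equation}
Define
\[
W=\{\omega:\eta\in\LL_0\otimes\Q,\ \ell_\omega|_{\LL_0}=0\},\qquad
W_+=\{\omega\in W:\ell_\omega=r\ell\text{ for some }r\ge0\}.
\]
By \eqref{eqn_pairing}, the monomials with $\omega\in W$ span a commutative algebra $\mathcal C$. The set $W_+$ is a half-space in a subspace of $W$.

Let $\cA$ be the span of the monomials whose $\omega$-weight is nonnegative for all $\omega\in W_+$. These are the $X^{\omega'}$ with $\eta'\in\LL$, $\ell_{\omega'}|_{\LL_0}=0$, and $\ell(\eta')\ge0$. Choose among them a monomial $T$ with $\ell(\eta')$ positive and minimal. Then $\cA$ is a skew polynomial ring in $T$ over a quantum torus, so it is noetherian. Also $T\cA=\cA T$ and $\mathcal C\subset\cA$.

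For $f\in\cA\Gamma$, put $(\int f)(\bar t)=\sum_{t\in\bar t}\varsigma(t)v^{Q(t)+\lambda(t)}f(t)$. The sum is finite by (H1), and $\int\Gamma=F$. For $X^\omega\in\cA$, a change of the summation variable gives
\begin{equation}\label{eqn_sum}
\textstyle\big(\int X^\omega f\big)(\bar t)=\varsigma(\eta)\,v^{\ell_\omega(\bar t)+\ell_\omega(\eta)/2-\lambda(\eta)}\big(\int f\big)(\bar t+\eta).
\end{equation}
In particular, each $P\in\mathcal C$ acts on $\int f$ as multiplication by a function $\widehat P$ on $\LL/\LL_0$. For $P=X^\omega$, this function is $\varsigma(\eta)v^{\ell_\omega-\lambda(\eta)}$.

\subsection{A finiteness lemma}
The three monomials of the $j$-th trinomial have $\omega$-weights $\epsilon_j\xi_j$, $-\eta_j$, and $\eta_j$. The least of these is attained at least twice exactly when $\epsilon_j\xi_j=\mu_j-|\eta_j|$ with $\mu_j\ge0$ and $\mu_j\eta_j=0$. We may therefore identify critical points with the vectors $\omega\in W$ for which this happens for every $j$.

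The hyperplanes $\eta_j=0$ and $\xi_j=\pm\eta_j$ cut $W_+$ into pointed rational cones. Subdivide these into a simplicial fan without adding rays. Choose an integral generator $\rho$ on each ray. For a cone $\sigma$ and a vector of integers $\delta=(\delta_\rho)$, let $\cT_\sigma^{\delta}$ be the span of the monomials with $\rho$-weight at least $\delta_\rho$ for all $\rho\in\sigma$. Put $\cA_\sigma=\cT_\sigma^0$.

\begin{lemma}\label{lemma_finite}
There is a $k\ge1$ such that $\cA\one\cap\bigcap_\sigma T^k\cA_\sigma\one\subset T\cA\one$.
\end{lemma}

\begin{proof}
We first show that $\mathcal G=\bigcap_\sigma\cA_\sigma\one$ is a finitely generated $\cA$-module. Let $R=\cT[u_\rho]$ be the polynomial ring with one central variable for each ray. It is noetherian. Grade it by giving a monomial of $\cT$ its vector of $\rho$-weights, and by giving $u_\rho$ minus the $\rho$-th basis vector. Setting all $u_\rho=1$ identifies $R_0$ with $\cA$.

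For a graded $R$-module $M$, let $M_\sigma$ be obtained by inverting the $u_\rho$ with $\rho\notin\sigma$. Thus $(R_\sigma)_\delta=\cT_\sigma^\delta$. Let $H^*(M)$ be the cohomology of the finite \v Cech complex
\[
\textstyle\prod_\sigma M_\sigma\to\prod_{\sigma<\sigma'}M_{\sigma\cap\sigma'}\to\cdots,
\]
indexed by the maximal cones in some order.

Take $M=R$, and suppose for a moment that the monomials commute. The part of degree $\delta$ is then the \v Cech complex of a coherent sheaf on the toric variety of our fan. This variety is proper over $\operatorname{Spec}\cA$, because the support of the fan is all of $W_+$ \cite[Theorem 3.4.11]{CLS}. Hence $H^i(R)_\delta$ is generated over $\cA$ by finitely many classes, which can be taken homogeneous for the grading by $\Z^N\oplus\Z^N$. The complex itself does not involve the multiplication. The true action of a monomial on a homogeneous class differs from the commutative action by a nonzero scalar. So the same classes generate $H^i(R)_\delta$ over the true algebra $\cA$.

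Any finitely generated graded $M$ fits into an exact sequence $0\to M'\to M''\to M\to0$, with $M''$ a finite sum of shifts of $R$ and $M'$ finitely generated. The long exact sequence and descending induction on $i$ show that every $H^i(M)_\delta$ is finitely generated over $\cA$. For the cyclic module $M=\bigoplus_\delta R_\delta\one$, we have $H^0(M)_0=\mathcal G$. This proves the claim.

The submodules $\mathcal G\cap T^{-k}\cA\one$ increase with $k$. Hence $\mathcal G\cap T^{-k}\cA\one\subset T^{1-k}\cA\one$ for some $k$. Multiply by $T^k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_support}}\label{sec_support_proof}
A generator $\rho$ which is critical and has $r>0$ satisfies (1). It also satisfies (4). Indeed, if $\omega'\preceq\rho$ and $\ell_{\omega'}=0$, then $\rho\pm\varepsilon\omega'$ lies in the same cell of the arrangement as $\rho$ for small $\varepsilon$. This cell is a ray, so $\omega'$ is a multiple of $\rho$, and the multiple is zero. Suppose, for a contradiction, that no such $\rho$ satisfies both (2) and (3).

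Let $\mathcal S$ be the set of $P\in\mathcal C$ such that $\widehat P(m\tau)\ne0$ for all large $m$. It is closed under multiplication. Fix a generator $\rho$ with $r>0$ and a maximal cone $\sigma\ni\rho$. Let $\mathfrak p\subset\cA_\sigma$ be the ideal spanned by the monomials of positive $\rho$-weight.

\smallskip\noindent
\emph{Claim. There is a $P\in\mathcal C$ such that $P\one\in\mathfrak p\one$, and $XPX^{-1}\in\mathcal S$ for every monomial $X\in\cA_\sigma$.}
\smallskip

The three weights of each trinomial are weakly ordered in the same way throughout $\sigma$. Multiplying on the left by the inverse of the least term gives
\[
\one=M_j\one+M_j'\one ,
\]
where $M_j,M_j'\in\cA_\sigma$ are scalar multiples of monomials and $M_j$ has the smaller weight. If $\rho$ is not critical, then $M_j,M_j'\in\mathfrak p$ for some $j$, and we take $P=1$.

Now let $\rho$ be critical, and let $\omega\preceq\rho$ be a critical point. Write $\omega_j=(\xi_j,\eta_j)$. If $\rho_j\ne0$, then $M_j'\in\mathfrak p$ and $M_j$ has $\rho$-weight zero. So the exponent vector of $M_j$ is a nonzero multiple of $\rho_j$. After replacing $\omega$ by a positive multiple, we can write
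\[
X^{\omega}=\gamma\prod_{j:\,\rho_j\neq0} M_j^{k_j},\qquad k_j\in\Z,\quad\gamma\in\mathbb K^\times .
\]
The $M_j$ commute, and $M_j\one\equiv\one$ modulo $\mathfrak p\one$. Moving the factors with $k_j<0$ to the other side and applying both sides to $\one$, we obtain $(X^\omega-\gamma)\one\in\mathfrak p\one$.

To find $\gamma$, apply $X^{\omega_j}$ to a function of one variable which is fixed by $M_j$. If $\eta_j\ne0$, there is such a function of the form $(\pm1)^tv^{\theta t(t+1)/2}$, where $\theta=-\xi_j/\eta_j$. The eigenvalue is $\pm v^{-\xi_j/2}$. If $\eta_j=0$ and $\mu_j>0$, take the function supported at $t=-1$ when $\epsilon_j=1$, and at $t=0$ when $\epsilon_j=-1$. The eigenvalues are $v^{-\mu_j}$ and $1$, respectively. In all cases the eigenvalue is $\pm v^{-(\xi_j+\mu_j)/2}$. Thus $\gamma=\pm v^{e(\omega)-\lambda(\eta)}$.

Put $P=X^\omega-\gamma$. If $X$ has $\omega$-weight $a$, then \eqref{eqn_conj} gives
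\[
\widehat{XPX^{-1}}(m\tau)=\pm v^{-\lambda(\eta)}\big(v^{a+m\ell_\omega(\tau)}\pm v^{e(\omega)}\big).
\]
If $\rho$ violates (2), take $\omega$ to be a multiple of $\rho$. Then $\ell_\omega(\tau)=0$ and $a\ge0>e(\omega)$, so the expression is nonzero. If $\rho$ violates (3), take $\omega$ with $\ell_\omega(\tau)\ne0$. Then the expression is nonzero for large $m$. This proves the claim.

Let $\delta\ge0$, and let $\delta'$ be obtained by adding $1$ to $\delta_\rho$. For a monomial $X\in\cT_\sigma^\delta$, we have $(XPX^{-1})X\one\in\cT_\sigma^{\delta'}\one$. The commutative algebra $\mathcal C$ preserves all the spaces $\cT_\sigma^{\delta}\one$. Taking products, we see that every element of $\cT_\sigma^\delta\one$ is sent into $\cT_\sigma^{\delta'}\one$ by some element of $\mathcal S$.

The monomial $T$ has $\rho$-weight zero whenever $r=0$. So we may start from $\one$ and repeat this step finitely often, for each $\sigma$, to obtain $P\in\mathcal S$ with $P\one\in\bigcap_\sigma T^k\cA_\sigma\one$. By Lemma \ref{lemma_finite}, $P-TP'\in I$ for some $P'\in\cA$. Lemma \ref{lemma_annihilate} now gives $\widehat PF=\int TP'\Gamma$. By \eqref{eqn_sum}, the right side at $m\tau$ is a linear combination of values of $F$ at points where $\ell>0$. Hence $\widehat P(m\tau)F(m\tau)=0$ for all $m$. This contradicts $P\in\mathcal S$. \qed

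\section{From the $R$-matrix to meridian discs}\label{sec_discs}

We write the colored bracket of a link in a solid torus in the form of Section \ref{sec_critical}. Its critical points are described in Section \ref{sec_weights} and converted into surfaces in Section \ref{sec_surfaces}.

\subsection{The state sum}
Let $\mathbb A=[0,1]\times\mathbb R/\Z$ and $U=\mathbb A\times[0,1]$. The bracket of a framed link in $U$ is a polynomial in the core curve. We write $\deg$ for its degree.

\begin{theorem}\label{thm_disc}
Let $J\subset U$ be a framed link with a distinguished component $J_0$, and let $p\ge0$ be an integer. Suppose that $\deg\langle J^n\rangle\le pn_0$ for every color $n$. If $p>0$, suppose also that $\deg\langle J_0^m\rangle=pm$ for all $m$. Then some meridian disc of $U$ meets $J_0$ transversely in $p$ points and misses the other components.
\end{theorem}

Orient $J$ and choose a diagram $D$ on $\mathbb A$. Call the direction of $\mathbb R/\Z$ \emph{forward}, and call $[0,1]\times\{0\}$ the \emph{seam}. We may assume that:
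\begin{itemize}
\item $D$ is a succession of cups, caps, and crossings, and both strands point forward at each crossing;
\item $D$ is connected and is not contained in a disc;
\item every component has an overpass and an underpass.
\end{itemize}
For an edge $\alpha$ of $D$, let $\rot(\alpha)\in\Z$ be its counterclockwise rotation number. Let $\iota_\alpha$ be the algebraic number of times it crosses the seam in the forward direction.

At a crossing, denote the incoming and outgoing half-edges of the over strand by $o,o'$, and those of the under strand by $u,u'$. A \emph{state} assigns integers $(a_\alpha,b_\alpha)$ to each edge and an integer $k$ to each crossing, subject to
\begin{equation}\label{eqn_state}
(a_{o'},b_{o'})=(a_o-k,\,b_o+k),\qquad (a_{u'},b_{u'})=(a_u+k,\,b_u-k).
\end{equation}
The sum $n_\alpha=a_\alpha+b_\alpha$ is constant along each component, and these constants form the color $n$ of the state. Put $w_\alpha=b_\alpha-a_\alpha$ and $h=\sum_\alpha\iota_\alpha w_\alpha$. Let $\LL$ be the lattice of states, and let $\LL_0$ be the kernel of $(n,h)$.

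Each crossing $c$ supplies five coordinates $t_j$, namely $a_o,b_u$ with $\epsilon_j=1$ and $a_{o'},b_{u'},k$ with $\epsilon_j=-1$. Its factor in $\Gamma$ is therefore
\[
\frac{\{a_o\}!\,\{b_u\}!}{\{a_{o'}\}!\,\{b_{u'}\}!\,\{k\}!}.
\]
Define $Q=\sum_cQ_c$ and $\lambda$ by
\[
Q_c=\begin{cases}\ \ \frac12(w_{o'}w_{u'}+k^2),&\sgn c=1,\\[2pt] -\frac12(w_ow_u+k^2),&\sgn c=-1,\end{cases}
\qquad
\lambda=-\sum_\alpha\rot(\alpha)w_\alpha-\frac12\sum_c\sgn(c)k_c .
\]
Finally, let $\varsigma=\prod_\alpha(-1)^{\rot(\alpha)w_\alpha}\prod_c\sgn(c)^{k_c}$.

Since every component passes both over and under, the coordinates $t_j$ determine a state by integral formulas. So they embed $\LL$ in $\Z^N$ as a direct summand. On $\LL^+$, the number $a$ decreases only at overpasses, where $a_{o'}\ge0$. Hence all $a_\alpha\ge0$, and likewise all $b_\alpha\ge0$. This gives (H1). If $a_o$ or $b_u$ is negative, then one of $a_{o'},b_{u'},k$ at the same crossing is negative. So (H2) holds with $m_j=1$ for $\epsilon_j=1$ and $m_j=3$ for $\epsilon_j=-1$.

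With $v=A^2$, the polynomial $\sum_hF(n,h)\zeta^h$ is the usual $R$-matrix state sum \cite{kirby_melvin,ohtsuki}. To fix conventions, let $V_n$ have basis $|a,b\rangle$ with $a+b=n$. The generator $\mathsf H$ acts by $b-a$, and
\[
\mathsf E|a,b\rangle=\tfrac{\{a\}}{\{1\}}|a-1,b+1\rangle,\qquad \mathsf F|a,b\rangle=\tfrac{\{b\}}{\{1\}}|a+1,b-1\rangle .
\]
The crossings contribute the matrix entries of
\[
v^{\mathsf H\otimes \mathsf H/2}\sum_k v^{k(k-1)/2}\,\frac{\{1\}^{2k}}{\{k\}!}\,\mathsf E^k\otimes \mathsf F^k
\]
and its inverse. The pivotal element is $(-v)^{\mathsf H}$, and $\zeta^{\mathsf H}$ is inserted at the seam. When all components are colored by $V_1$, the Kauffman relations hold and the core curve has the value $\zeta+\zeta^{-1}$. The parallel $J^n$ corresponds to the tensor powers $V_1^{\otimes n_i}$. Consequently $\sum_hF(n,h)\zeta^h$ equals $\langle J^n\rangle$ plus an integral combination of the $\langle J^{n'}\rangle$ with $n'\le n$, $n'\ne n$.

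\subsection{Weight systems}\label{sec_weights}
Mark a point on an edge $\alpha_0$ of $J_0$. Assign a rational number $x_f$ to each face $f$ of $D$. At each crossing, assign rational numbers $Y,Z$, and also numbers $y,z$ to each of the four half-edges. Write $x^l_\alpha$ and $x^r_\alpha$ for the numbers on the faces to the left and right of an edge or half-edge $\alpha$. With the five coordinates at a crossing we associate five triples:
\[
\begin{array}{c|ccc}
t_j&P_j^0&P_j^+&P_j^-\\ \hline
a_\alpha\ \ (\alpha=o,o')&Y+z_\alpha&y_\alpha+x^l_\alpha&y_\alpha+x^r_\alpha\\
b_\alpha\ \ (\alpha=u,u')&Z+y_\alpha&z_\alpha+x^l_\alpha&z_\alpha+x^r_\alpha\\
k&Y+Z&x_1+x_3&x_2+x_4
\end{array}
\]
Here $x_1,x_2,x_3,x_4$ belong to the faces to the left of, behind, to the right of, and ahead of the crossing.

\begin{definition}[Weight system]
These numbers form a \emph{weight system of type $(r,s)$} if:
\begin{enumerate}
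\item $x$ takes the same value on the two faces which meet $\partial\mathbb A$;
\item $y_o=y_{o'}$ and $z_u=z_{u'}$ at each crossing;
\item from the start to the end of an edge $\alpha$, the pair $(y,z)$ changes by $(-r\iota_\alpha,r\iota_\alpha)$, and by a further $(s,s)$ if $\alpha=\alpha_0$;
\item in each triple, the maximum is attained at least twice.
\end{enumerate}
\end{definition}

Given a weight system, let $\eta$ be the rational state with $a_\alpha=-b_\alpha=\frac12(x^l_\alpha-x^r_\alpha)$. Its value of $k$ at a crossing is $\frac12\sgn(c)(x_1+x_3-x_2-x_4)$. Condition (1) says that $\eta\in\LL_0\otimes\Q$. In all five cases $|\eta_j|=\frac12|P_j^+-P_j^-|$. Put
\[
\nu_j=\tfrac12(P_j^++P_j^-)-P_j^0,\qquad \mu_j=\nu_j+|\eta_j|,
\]
so that $\xi_j=\epsilon_j\nu_j$. Condition (4) says exactly that $\mu_j\ge0$ and $\mu_j\eta_j=0$. For each crossing, set
\[
S_c=\tfrac12\max(x_1+x_3-x_2-x_4,\,0)+\tfrac12(\mu_o+\mu_{o'}+\mu_u+\mu_{u'}),
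\]
where the first four coordinates are indexed by their half-edges.

\begin{lemma}\label{lemma_weights}
A weight system of type $(r,s)$ gives a critical point $\omega=(\eta,\mu)$ with $\ell_\omega=rh-sn_0$ and
\begin{equation}\label{eqn_exponent}
e(\omega)=\sum_\alpha\rot(\alpha)(x_\alpha^l-x_\alpha^r)-\sum_cS_c+s .
\end{equation}
Every critical point with $\ell_\omega=rh-sn_0$ arises in this way.
\end{lemma}

\begin{proof}
For a half-edge $\alpha$, define the linear form $\pi_\alpha=(z_\alpha-\frac12x^r_\alpha)a_\alpha+(y_\alpha-\frac12x^l_\alpha)b_\alpha$. We claim that, for arbitrary numbers $x,y,z,Y,Z$ at a crossing $c$,
\begin{equation}\label{eqn_local}
\sum_{j\text{ at }c}\epsilon_j\nu_jt_j-d(Q_c)_\eta=\pi_{o'}+\pi_{u'}-\pi_o-\pi_u+(y_o-y_{o'})n_o+(z_u-z_{u'})n_u
\end{equation}
on the five-dimensional space of solutions of \eqref{eqn_state}. To check this, compare coefficients. On both sides, those of $Y$ and $Z$ vanish. Those of $y_o,z_o,y_{o'},z_{o'}$ are $a_o,-a_o,-a_{o'},a_{o'}$. Those of $z_u,y_u,z_{u'},y_{u'}$ are $b_u,-b_u,-b_{u'},b_{u'}$. For the $x_i$, we use
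\[
2\,d(Q_c)_\eta=(x_1+x_3-x_2-x_4)k+\begin{cases}(x_4-x_1)w_{o'}+(x_3-x_4)w_{u'},&\sgn c=1,\\ (x_1-x_2)w_o+(x_2-x_3)w_u,&\sgn c=-1.\end{cases}
\]
On both sides of \eqref{eqn_local}, twice the coefficient of $x_i$ is then given by the table
\[
\begin{array}{c|cccc}
\sgn c&x_1&x_2&x_3&x_4\\ \hline
1&b_o-b_{u'}&a_o+b_u&a_u-a_{o'}&-b_{o'}-a_{u'}\\
-1&b_u-b_{o'}&b_o+a_u&a_o-a_{u'}&-a_{o'}-b_{u'}
\end{array}
\]

For a weight system, sum \eqref{eqn_local} over the crossings. By (2), $\ell_\omega$ is the sum over the edges of $\pi_{\mathrm{start}}-\pi_{\mathrm{end}}$. Condition (3) is equivalent to
\begin{equation}\label{eqn_jump}
\pi_{\mathrm{start}}-\pi_{\mathrm{end}}=r\iota_\alpha w_\alpha-s\,\delta_{\alpha,\alpha_0}n_\alpha
\end{equation}
for every edge $\alpha$. Hence $\ell_\omega=rh-sn_0$.

Conversely, let $\omega$ be a critical point with this $\ell_\omega$. By \eqref{eqn_state}, the values $a_\alpha$ of $\eta$ form a cycle on the planar graph $D$. So they have the form $\frac12(x^l_\alpha-x^r_\alpha)$, and $h(\eta)=0$ gives (1).

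The space $\LL\otimes\Q$ is cut out of the product of the five-dimensional spaces by equating $(a,b)$ at the two ends of each edge. A linear form which vanishes on it is a combination of these equations. So there are forms $\pi_\alpha$ in $a_\alpha,b_\alpha$, one for each half-edge, which satisfy \eqref{eqn_jump} and
\[
\sum_{j\text{ at }c}\xi_jt_j-d(Q_c)_\eta=\pi_{o'}+\pi_{u'}-\pi_o-\pi_u .
\]
These forms define the numbers $y,z$, and (3) holds. Choose $Y$ and $Z$ so that $\nu_o=\xi_o$ and $\nu_u=\xi_u$. Subtracting the last equation from \eqref{eqn_local} leaves a linear relation among $a_{o'},b_{u'},k,n_o,n_u$. These five forms are independent. Hence (2) holds and $\epsilon_j\nu_j=\xi_j$ for all $j$, which gives (4).

It remains to compute the exponent. We have
\[
\lambda(\eta)=\sum_\alpha\rot(\alpha)(x^l_\alpha-x^r_\alpha)-\tfrac14\sum_c(x_1+x_3-x_2-x_4).
\]
For the coordinate $k$, we have $\xi_j+\mu_j=\frac12|x_1+x_3-x_2-x_4|$. Next put $\beta_\alpha=y_\alpha+z_\alpha-\frac12(x^l_\alpha+x^r_\alpha)$. By (2), the other four $\xi_j$ at a crossing have sum $\beta_{o'}+\beta_{u'}-\beta_o-\beta_u$. By (3), the total of these sums is $-2s$. Substituting in the definition of $e(\omega)$ gives \eqref{eqn_exponent}.
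\end{proof}

\subsection{The surface of a weight system}\label{sec_surfaces}
Consider a weight system of type $(r,s)$ with $r>0$ and $s\ge0$. After scaling, all weights and $r,s$ are even integers. Adding the same large even constant to all weights does not change $\omega$. We do this, so that all triangle inequalities needed below hold.

We recall a standard fact. Suppose the edges of a tetrahedron have nonnegative even weights which satisfy the triangle inequalities. These are the edge weights of a normal surface if and only if the largest of the three sums of opposite weights is attained at least twice. The surface is then unique. Its quadrilaterals miss the pair of edges with the smallest sum, and their number is half the difference between the largest and smallest sums. Indeed, after these quadrilaterals are subtracted, the three sums are equal, and the remaining weights are those of a union of vertex triangles.

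\begin{lemma}\label{lemma_surface}
The weight system defines a properly embedded surface $G\subset U$ whose boundary consists of $r$ meridians. It meets $J_0$ transversely in $s$ points and misses the rest of $J$. Suppose a component $G'$ of $G$ has $r'$ boundary curves and meets $J_0$ in $s'$ points. Then $G'$ determines a critical point $\omega'\preceq\omega$ with
\[
\ell_{\omega'}=r'h-s'n_0,\qquad \chi(G')=e(\omega')+r' .
\]
Likewise $\chi(G)=e(\omega)+r$.
\end{lemma}

\begin{proof}
Over a generic level $[0,1]\times\{\ast\}$ of $\mathbb A$ lies a rectangle in $U$, punctured by $J$. Regard its top and bottom sides as two ideal vertices $\mathsf N$ and $\mathsf S$. Triangulate it using its two vertical sides, one vertical arc between each pair of consecutive punctures, and arcs from each puncture straight up to $\mathsf N$ and straight down to $\mathsf S$. Give the vertical arcs the weights $x_f$, the upward arcs the weights $y$, and the downward arcs the weights $z$. The changes prescribed by (3) are made at the seam and at the marked point.

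The weights determine a normal system of arcs and circles in the rectangle. We join these systems across successive slices of $U$. Then $\chi(G)$ is the sum over the slices of the Euler characteristic of the piece of $G$, minus that of its incoming system. We call this difference the contribution of the slice.

\emph{Crossings.} The incoming triangulation is carried to the outgoing one by five flips. First flip the downward arc of the over strand to a loop based at $\mathsf N$, of weight $Y$. Next flip the upward arc of the under strand to a loop based at $\mathsf S$, of weight $Z$. The vertical arc of weight $x_2$ is now a diagonal of a quadrilateral whose sides have weights $x_1,Y,x_3,Z$, in cyclic order. Flip it to the arc of weight $x_4$. This exchanges the two punctures, with the one attached to $\mathsf N$ passing above the other. Finally, flip the two loops to the arcs of weights $z_{o'}$ and $y_{u'}$.

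Each flip inserts a tetrahedron. Its sums of opposite weights form the corresponding triple $(P_j^0,P_j^+,P_j^-)$, so (4) provides a normal surface in it. A normal disc meets the two incoming faces in a single arc, unless it is a quadrilateral which misses both diagonals. In that case it meets them in two arcs. There are $S_c$ such quadrilaterals in the five tetrahedra. So the contribution is $-S_c$.

\emph{Cups and caps.} Sweep the normal system in the two triangles around the strand along the half-turn. Let $x$ and $x'$ be the weights on the outside and the inside of the turn. The swept system has $\frac12(x+x')$ arcs. The contribution is $\frac12(x+x')-x$ for a cup, and $x'-\frac12(x+x')$ for a cap. Both equal $\frac12(x'-x)$. Since the inside of a counterclockwise turn is on the left, the cups and caps contribute $\sum_\alpha\rot(\alpha)(x^l_\alpha-x^r_\alpha)$ in total.

\emph{The marked point.} Here $s$ circles appear around a puncture. Fill them with meridian discs of $J_0$. The contribution is $s$.

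\emph{The seam.} Here $r$ arcs parallel to the top side disappear, and $r$ arcs parallel to the bottom side appear. Close them off with disjoint discs, whose remaining boundary arcs lie on $\partial U$ and cross the top or the bottom, respectively. The discs of the first kind contribute $0$, and those of the second kind contribute $r$.

Comparison with \eqref{eqn_exponent} gives $\chi(G)=e(\omega)+r$. Now follow a boundary curve from one of the arcs across the bottom. Its two ends wind forward along the two sides of $U$, rising by $r$ positions at each passage through the seam. By (1), the two sides carry the same number of strands. Hence the ends reach the top together and are joined by a single arc. So $\partial G$ consists of $r$ meridians, each containing one top arc and one bottom arc.

The intersection numbers of a component $G'$ with the arcs of the triangulations therefore form a weight system of type $(r',s')$. Let $\omega'$ be its critical point. In each tetrahedron, the quadrilaterals of $G'$ are among those of $G$, so $\omega'\preceq\omega$. The same count of contributions applies to $G'$.
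\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_disc}]
Let $\ell=h-pn_0$. It is nonzero, because $D$ contains a cycle running around $\mathbb A$. By hypothesis, $F$ vanishes where $\ell>0$. If $p=0$, let $\tau=0$. If $p>0$, let $\tau$ have $n_0=1$, $h=p$, and all other $n_i=0$. In both cases $F(m\tau)\ne0$ for all $m\ge0$.

Take $\omega$ from Theorem \ref{thm_support}. By Lemmas \ref{lemma_weights} and \ref{lemma_surface}, a positive multiple of $\omega$ gives a surface $G$ of type $(r,pr)$ with $\chi(G)\ge r>0$.

Every component $G'$ has $s'=pr'$. This is clear if $p=0$, and it is Theorem \ref{thm_support}(3) if $p>0$. Thus a closed component has $\ell_{\omega'}=0$. By Theorem \ref{thm_support}(4), it has $\omega'=0$, and hence $\chi(G')=0$. So some component with boundary has positive Euler characteristic. It is a meridian disc, with $r'=1$ and $s'=p$.
\end{proof}

\section{Sharp lower bounds on the virtual $2$-genus}\label{sec_sharp}

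In Section \ref{sec_annuli} we pass from discs in a solid torus to annuli in a thickened surface. The main theorem follows in Section \ref{sec_main}.

\subsection{Destabilizing annuli}\label{sec_annuli}
We use two results of Myers \cite[Theorem 1.1 and Lemma 2.1]{myers}. A compact connected orientable $3$-manifold with boundary is \emph{excellent} if it is irreducible, is not a ball, has incompressible boundary, and all its incompressible annuli and tori are boundary parallel.
\begin{enumerate}
\item[(M1)] A compact connected orientable $3$-manifold without sphere boundary components contains a knot with excellent exterior.
\item[(M2)] Let $M'$ be obtained by cutting a compact connected orientable $3$-manifold $M$ along a connected two-sided surface of negative Euler characteristic. Suppose that the components of $M'$ are excellent, and that the two copies of the surface and their complement in $\partial M'$ are incompressible. Then $M$ is excellent.
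\end{enumerate}

Let $J_0\subset U$ be the Whitehead curve, with its usual two-crossing diagram. It meets a meridian disc $\Delta_0$ twice.

\begin{lemma}\label{lemma_whitehead}
$\deg\langle J_0^m\rangle=2m$ for all $m$.
\end{lemma}

\begin{proof}
Choose the clasp so that the all-$A$ state consists of two essential circles and one contractible circle. Each crossing joins two different circles, so the diagram is $A$-adequate. Its parallels are then $A$-adequate as well \cite{LT}. Give $A$ degree $1$ and the core curve degree $2$. By the usual argument, only the all-$A$ state of the $m$-th parallel contributes in the top total degree. This state has $2m$ essential circles, and no state has more.
\end{proof}

\begin{proposition}\label{prop_annulus}
Let $D$ be a diagram of a link $L\subset\Sigma\times[0,1]$, with $\Sigma$ connected. Suppose that some essential simple closed curve $\gamma$ has intersection number zero with every multicurve occurring in any $\langle D^n\rangle_\Sigma$. Then $L$ has a destabilization.
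\end{proposition}

\begin{proof}
There is a handlebody $H\subset\operatorname{int}U$ containing $J_0$ such that $\Delta=H\cap\Delta_0$ is a disc and $(\partial H,\partial\Delta)\cong(\Sigma,\gamma)$. If $\gamma$ is nonseparating, add small handles to a concentric solid torus. If $\gamma$ separates, view $J_0$ as a Hopf link whose components are joined by a band running once around $U$. Take a neighborhood of the Hopf link and the band, and add small handles on either side of $\Delta$.

Identify $\Sigma\times[0,1]$ with a collar outside $H$ which meets $\Delta_0$ in $\gamma\times[0,1]$. Write $\Sigma_0=\partial H$ and $\Sigma_1$ for its boundary components. Let $O$ be the closure of the rest of $U$.

We now construct an auxiliary link $J_1\subset H\cup O$, disjoint from $\Delta_0$ and $J_0$, with two properties.
\begin{enumerate}
\item A disc in $H\smallsetminus J_1$ whose boundary is essential in $\Sigma_0$ meets $J_0$ at least twice.
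\item $\Sigma_1$ is incompressible in $O\smallsetminus J_1$.
\end{enumerate}

For (1), cut the exterior of $J_0$ in $H$ along the pair of pants contained in $\Delta$. In each piece, choose a knot as in (M1). The curve $\gamma$ and the meridians of $J_0$ are essential in the boundaries of the pieces, so the hypotheses of (M2) hold. The exterior in $H$ of $J_0$ and the chosen knots is therefore excellent. It contains no compressing disc, and no incompressible annulus joining $\Sigma_0$ to the boundary torus of $J_0$. This is (1).

For (2), cut $O$ along the annulus $\Delta_0\cap O$. The result $O'$ has boundary homeomorphic to $\Sigma$, and the core of the annulus corresponds to $\gamma$. Choose a knot in $O'$ as in (M1). The annulus is incompressible in the complement of this knot. A compressing disc for $\Sigma_1$ meets it in circles and in arcs with both ends on $\Sigma_1$. These can be removed by innermost disc and outermost arc surgeries. We would then have a compressing disc for $\partial O'$ missing the knot, which is impossible.

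Let $J=J_0\cup J_1\cup L$. By hypothesis, every parallel of $L$ is a skein combination of links which miss $\Delta_0$. Hence $\deg\langle J^n\rangle\le2n_0$. By Lemma \ref{lemma_whitehead} and Theorem \ref{thm_disc}, some meridian disc $E$ misses $J_1\cup L$ and meets $J_0$ at most twice. Choose such an $E$ with the fewest circles of intersection with $\Sigma_0\cup\Sigma_1$. It does meet $J_0$, by Lemma \ref{lemma_whitehead}.

Every circle of intersection is essential in $\Sigma_0$ or $\Sigma_1$, for otherwise a disc exchange would reduce their number. An innermost circle on $E$ bounds a subdisc. This subdisc cannot lie in $\Sigma\times[0,1]$, and by (2) it cannot lie in $O$. By (1), it contains both points of $E\cap J_0$. So there is only one innermost circle, and all the circles are concentric in $E$. The innermost lies on $\Sigma_0$ and the outermost lies on $\Sigma_1$. Hence two consecutive circles bound an annulus in $\Sigma\times[0,1]\smallsetminus L$ joining essential curves on $\Sigma_0$ and $\Sigma_1$. Such an annulus is isotopic to a vertical one.
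\end{proof}

\subsection{The main theorem}\label{sec_main}

\begin{theorem}[Main Theorem]\label{thm_main}
For every virtual link $L$, there is a sequence $\bn$ of colors such that $g(B_{\bn}(L))=\vg(L)$.
\end{theorem}

\begin{proof}
We may assume that $\vg(L)>0$. Let $D$ be a diagram of the irreducible representative, with self-writhes zero. Let $\Sigma$ be the union of the components of its surface which have positive genus. Apply Proposition \ref{prop_annulus} to each component of $\Sigma$, using colors which vanish on the rest of the link. It follows that the multicurves $C$ with $c_n(C)\ne0$ for some $n$ fill $\Sigma$.

Finitely many of them already fill, since an increasing chain of essential subsurfaces stabilizes. Thus there are colors $n^1,\ldots,n^k$ and a filling tuple $C^0$ with $c(C^0)\ne0$, where
\[
c(C_1,\ldots,C_k)=c_{n^1}(C_1)\cdots c_{n^k}(C_k).
\]

Distinct tuples can have the same virtual type, so their coefficients might cancel. To prevent this, we repeat each layer. Take $\bn=(n^1,\ldots,n^k,n^1,\ldots,n^k)$. By Lemma \ref{lemma_filling}, $[C^0,C^0]$ is a basis element of genus $g(\Sigma)=\vg(L)$. The tuples which contribute to it are exactly the $(C,C)$ with $C$ in the mapping class group orbit $\mathcal O$ of $C^0$. Its coefficient in $B_{\bn}(L)$ is therefore
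\[
\sum_{C\in\mathcal O}c(C)^2 .
\]
This is a finite sum of squares of real Laurent polynomials which are not all zero. So it is nonzero, and the theorem follows from Proposition \ref{prop_invariance}.
\end{proof}

\section{Examples $\&$ Applications}\label{sec_applications}

\subsection{The virtual trefoil}
The positive virtual trefoil has a diagram $D$ on the torus with a single twist region of two crossings. Its surface bracket is $A^2\alpha+(1-A^{-4})\beta$, where $\alpha$ and $\beta$ have slopes $1$ and $-1$. The pair $(\alpha,\beta)$ fills, and a quarter turn of the torus exchanges the two curves. After correcting the writhe, we obtain
\[
A^{12}B_{(1,1)}=\big(A^4+(1-A^{-4})^2\big)d^2+2A^2(1-A^{-4})\,[\alpha,\beta].
\]
Thus two uncabled layers give the virtual $2$-genus, which is $1$.

\subsection{Comparison with the $U_q(\mathfrak{gl}(m|n))$ polynomials}
Let $g(\Sigma)=g\ge2$, and let $\alpha$ be an essential separating curve. Let $\beta$ be its image under a high power of a pseudo-Anosov map, so that the pair fills. Let $L$ be the layered link with $\alpha$ above $\beta$. By Lemma \ref{lemma_filling}, $\vg(L)=g$. The stacked bracket which keeps one component in each of two layers is the class of $L$ itself.

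The prismatic $U_q(\mathfrak{gl}(m|n))$ polynomial of \cite{CDP} is a sum over labelings of the arcs by $1,\ldots,m+n$. Its homological variables record the class of the cycle formed by the labels greater than $m$. The formulas in \cite[Section 4.3]{CDP} show that at any crossing, either both strands keep their labels or the label on the over strand strictly increases. Since $\alpha$ is closed and only passes over, its label is constant. The label on $\beta$ is then constant too. Both curves are null-homologous, so the homological variables do not occur. The same argument applies to every parallel of $L$. Hence the symplectic rank is zero for all $m,n$ and all parallels.

\subsection{The surface bracket of the minimal representative}
For a virtual link $L$, let $\Sigma$ and $c_n$ be as in the proof of Theorem \ref{thm_main}. Let $\Sigma'$ and $c_n'$ be the same data for a link $L'$ with the same number of components.

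\begin{theorem}\label{thm_surface}
$L$ and $L'$ have the same stacked brackets if and only if there is an orientation preserving homeomorphism $\psi:\Sigma\to\Sigma'$ with $c_n(C)=c_n'(\psi C)$ for all colors $n$ and multicurves $C$.
\end{theorem}

\begin{proof}
The condition is clearly sufficient. Suppose the stacked brackets agree. If $\vg(L)=0$, then both surfaces are empty by Theorem \ref{thm_main}, and we compare the brackets with one layer. Otherwise, the type $[C^0,C^0]$ from Theorem \ref{thm_main} occurs for $L'$, and there is a corresponding type for $L'$ which occurs for $L$. By Lemma \ref{lemma_filling}, we may identify $\Sigma'$ with $\Sigma$.

Append arbitrary multicurves $E_1,\ldots,E_l$, with arbitrary colors $m^1,\ldots,m^l$, to the tuple $(C^0,C^0)$. The new tuple fills, so it has finite stabilizer in the mapping class group. Comparing its coefficients for $L$ and $L'$ gives
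\[
\sum_\phi c(\phi C^0)^2\prod_ic_{m^i}(\phi E_i)=\sum_\psi c'(\psi C^0)^2\prod_ic'_{m^i}(\psi E_i).
\]
Here $\phi$ and $\psi$ run over the finitely many mapping classes with $c(\phi C^0)\ne0$ and $c'(\psi C^0)\neq0$.

Each product is a character of the free commutative monoid on the pairs $(m,E)$. On the left, the character given by $\phi=\mathrm{id}$ has a nonzero total coefficient, since that coefficient is a sum of squares. By linear independence of characters, it also occurs on the right.
\end{proof}

\subsection{Finite type invariants}
Following Kauffman \cite{kauffman}, an invariant of oriented virtual links has \emph{order at most $j$} if its alternating sum over the crossing changes at any $j+1$ classical crossings vanishes.

\begin{theorem}\label{thm_finite_type}
Let $L$ and $L'$ be virtual links on which all rational finite type invariants agree. Then:
\begin{enumerate}
\item $\vg(L)=\vg(L')$, and the conditions of Theorem \ref{thm_surface} hold;
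\item if $L'$ is classical, then so is $L$;
\item if $L'$ is the unknot, then so is $L$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $j+1$ crossings of a diagram. For each chosen self-crossing, add a curl of the opposite sign, and change the curl whenever the crossing is changed. Add fixed curls to make all self-writhes zero. The $2^{j+1}$ resulting diagrams have the same Kauffman states. For each tuple of states, the alternating sum of its weights is a power of $A$ times a product of $j+1$ factors, each vanishing at $A=1$. So after setting $A=e^\hbar$, the coefficient of $\hbar^j$ in each coordinate of $B_{\bn}$ has order at most $j$. Hence $L$ and $L'$ have the same stacked brackets. Claims (1) and (2) follow from Theorem \ref{thm_main}.

In (3), $L$ is now a classical knot whose zero-framed parallels have the brackets of unlinks. We follow the reduction recorded in \cite{ren}. Let $K_1\cup K_2$ be the untwisted Bing double of $L$. Its parallels are satellites of $L$, so they too have the brackets of unlinks. The exterior of $K_2$ is a solid torus containing $K_1$. The bracket of $K_1^m$ in this solid torus is a polynomial in the core. Coloring $K_2$ by the $i$-th Jones--Wenzl idempotent shows that this polynomial takes the value $d^m$ at $-A^{2i+2}-A^{-2i-2}$, for every $i\ge0$. So it is constant. By Theorem \ref{thm_disc} with $p=0$, the Bing double is split.

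If $L$ were nontrivial, the exterior of its Bing double would be the union of the exterior of $L$ and that of the Borromean rings along an incompressible torus. It would then be irreducible, a contradiction.
\end{proof}

\end{document}
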